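\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\newtheorem{df}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill\rule{2.5mm}{2.5mm}\medskip}

\begin{document}

\title{Regularization by noise, Girsanov transform and covariance measure structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask which Gaussian noises make every differential equation with bounded Borel drift well posed. For stationary increments and a regularly varying spectral density, we give a necessary and sufficient integral test on the variance. For regular covariance measures, the test says that the measure has {\em infinite logarithmic energy}. It is satisfied by some processes with zero quadratic variation, for which Girsanov's theorem is false. Our general results do not need stationarity, and the negative one does not need Gaussianity.
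\end{abstract}

\section{Introduction}

A differential equation with a bounded Borel vector field may have no solution, or many. Zvonkin \cite{Zv} and Veretennikov \cite{Ve} showed that adding a Brownian motion removes both defects, and Davie \cite{Da} proved that this happens for almost every fixed trajectory; see also \cite{Sh}. For another continuous process $X$ in $\R^d$, one is led to the equation
\begin{equation}\label{E}
Z_t=x+\int_s^t b(r,Z_r)\,dr+X_t-X_s,\qquad t\in[s,1].
\end{equation}
We call $X$ {\em regularizing} if, for each bounded Borel $b$, almost surely (\ref{E}) has exactly one solution for all $(s,x)$. For non-Markovian Gaussian noises there are two main methods:
\begin{description}
\item{$\bullet$} the Girsanov transform, used in \cite{NO} for the fractional Brownian motion (fBm) and in \cite{DMR} for other Volterra processes;
\item{$\bullet$} averaging of the drift along the trajectories, combined with a sewing argument, see \cite{CG,Le,GG}.
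\end{description}

The best understood case is the fBm with Hurst index $H$. These works cover bounded drifts for $H\le\frac12$, and drifts which are H\"older of order greater than $1-\frac1{2H}$ for $H>\frac12$. In the opposite direction, Hess-Childs and Rowan \cite{HR} recently proved that in the plane no noise with H\"older exponent greater than $\frac12$ restores uniqueness for all bounded continuous drifts. These statements belong to the scale of powers. They leave out the noises which are smoother than Brownian motion by less than a power, so they do not tell which property of the noise produces uniqueness.

The transition takes place inside a class introduced by Kruk, Russo and Tudor \cite{KRT}: the processes whose covariance is the distribution function of a signed measure $\mu$ on the square. They built a Malliavin calculus for this class without using a Volterra kernel, and identified the quadratic variation with the mass of $\mu$ on the diagonal. They left open the Girsanov transform and its application to equations such as (\ref{E}). We shall see that mass on the diagonal is needed for the Girsanov transform, but not for uniqueness.

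\smallskip

Our aim is to determine the regularizing Gaussian noises from their covariance. Let the components of $X$ be independent copies of a centered Gaussian process with stationary increments, variance $Q(t)$, and a spectral density which is regularly varying at infinity with index less than one. We prove, see Theorem \ref{tspec}, that in every dimension $X$ is regularizing if and only if
\begin{equation}\label{test}
\int_0^1\Big(\inf_{r\le t\le 1}\frac{Q(t)}{t}\Big)\frac{dr}{r}=\infty .
\end{equation}
When the spectral density is also monotone, this means that the paths do not belong to the Sobolev space $H^{1/2}$. In terms of a covariance measure which is regular near the diagonal, see Theorem \ref{tmeas}, the condition is
\begin{equation}\label{logen}
\int_{[0,1]^2}\log\frac1{|t-s|}\,d|\mu|(s,t)=\infty .
\end{equation}
For instance, if $Q(t)$ behaves like $t/\log^{\nu}(1/t)$, the noise is regularizing exactly when $\nu\le1$. For $0<\nu\le1$ it has zero quadratic variation, and some bounded deterministic drift makes its law singular. Above the threshold we obtain strong solutions and a flow of homeomorphisms. Below it, for $d\ge2$, pathwise uniqueness fails for a continuous divergence free drift.

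The two directions come from general results. Theorem \ref{tpos} uses a lower bound on the norm of Wiener integrals of step functions, and needs no kernel, filtration or stationarity. Its proof starts from the observation that on a fine grid $X$ contains a Brownian motion with a small diffusivity $\lambda$. We show that two solutions at distance $2^{-j}$ then remain at distance $2^{-cj}$ during a time of order $j\lambda$. The test expresses that these times have an infinite sum along a geometric sequence of values of $j$. Theorem \ref{tneg} uses only an upper bound on the regularized quadratic variation of the paths.

Several tools are borrowed. The estimate on Brownian flows is from \cite{MNP} and rests on \cite{Da}. The treatment of null sets follows \cite{Da}, and the comparison of an arbitrary solution with a H\"older flow follows \cite{Sh}. Random shear flows acting on successive scales were used to destroy uniqueness in \cite{HR}. We reach the exact threshold by estimating moments of the distance between two particles, as is done for isotropic stochastic flows \cite{BH}.

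Some questions are not settled here:
\begin{description}
\item{$\bullet$} a criterion for arbitrary covariances, since without regularity the hypotheses of Theorems \ref{tpos} and \ref{tneg} are not complementary;
\item{$\bullet$} uniqueness in law below the threshold, and uniqueness from one fixed initial point when $d=1$.
\end{description}

Section 2 contains the definitions and the Brownian estimate. In Section 3 we average a Borel function along Gaussian trajectories. Section 4 proves existence and uniqueness, and Section 5 constructs the counterexamples. In Section 6 we derive the tests (\ref{test}) and (\ref{logen}) and treat the bifractional Brownian motion. Section 7 characterizes the Gaussian processes which admit a Girsanov transform for all bounded drifts.

\section{Preliminaries}

We work on $[0,1]$; a linear change of time carries every statement to other compact intervals. The process $X$ is continuous, takes values in $\R^d$, and $X_0=0$. By $W$ we denote a standard Brownian motion in $\R^d$, and by $c,C$ positive constants which may change from line to line. A solution of (\ref{E}) is any continuous function which satisfies it. No adaptedness is required.

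\begin{df}
$X$ is {\bf regularizing} if for every bounded Borel $b:[0,1]\times\R^d\to\R^d$ there is an event of probability one on which (\ref{E}) has exactly one solution for every $(s,x)\in[0,1]\times\R^d$.
\end{df}

By concatenation of solutions, it is enough to check this property on finitely many consecutive intervals covering $[0,1]$.

We call $X$ a {\bf Gaussian noise} if its components are independent copies of a centered Gaussian process $X^1$. For a step function $\varphi=\sum_i a_i1_{]t_{i-1},t_i]}$ we put
\[
\|\varphi\|_{\HH}^2=E\Big(\sum_i a_i(X^1_{t_i}-X^1_{t_{i-1}})\Big)^2 ,
\]
and $\HH$ is the associated Hilbert space. As in \cite{KRT}, $X$ has a {\bf covariance measure} $\mu$ if $\mu$ is a finite signed measure on $[0,1]^2$ and $\|\varphi\|_\HH^2=\int\varphi\otimes\varphi\,d\mu$. The unit ball of the Cameron--Martin space of $X^1$ consists of the functions $g(t)=E(\zeta X^1_t)$, where $\zeta$ is in the closed linear span of $X^1$ and $E\zeta^2\le1$. For standard facts on Gaussian measures we refer to \cite{Bo}.

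\begin{df}
For $0<\eps\le1$, a subdivision $0=t_0<\dots<t_m=1$ is {\bf $\eps$-separated} if $t_i-t_{i-1}\ge\eps$ for all $i$. We denote by $\lambda(\eps)$ the largest constant such that
\begin{equation}\label{lam}
\|\varphi\|_\HH^2\ge\lambda(\eps)\,\|\varphi\|_{L^2}^2
\end{equation}
for every step function on an $\eps$-separated subdivision.
\end{df}

The function $\lambda$ is nondecreasing and bounded. Inequality (\ref{lam}) is a form of Berman's local nondeterminism \cite{Be}, with a constant independent of the number of points.

\begin{lem}\label{lsum}
Let $X$ be a Gaussian noise and $(t_i)$ an $\eps$-separated subdivision. Then $(X_{t_i})_i$ has the law of $(\sqrt{\lambda(\eps)}\,W_{t_i}+Y_i)_i$, where $(Y_i)$ is independent of $W$.
\end{lem}
{\bf Proof: } By (\ref{lam}), the difference of the covariance matrices of $(X_{t_i})$ and $(\sqrt{\lambda(\eps)}W_{t_i})$ is nonnegative definite. \qed

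We recall Proposition 7 of \cite{MNP}. For $p\ge1$ and a smooth compactly supported drift $g$ with $|g|\le1$, the solution $Z^x$ of $dZ=g(t,Z)dt+dW$, $Z_0=x$, satisfies
\begin{equation}\label{mnp}
\sup_{t\le1,\ x\in\R^d}E\,|\partial_xZ^x_t|^p\le\Lambda_p ,
\end{equation}
where $\Lambda_p\ge2$ depends only on $p$ and $d$.

\begin{lem}\label{lflow}
Let $g$ be Borel, bounded by $1$, and Lipschitz in $x$ uniformly in $t$. Let $Y$ be a continuous function and $\lambda>0$. The flow $\phi$ of $dZ=g(t,Z)dt+\sqrt\lambda\,dW+dY$ satisfies
\[
E|\phi_{s,t}(x)-\phi_{s,t}(y)|^p\le\Lambda_p^{1+(t-s)/\lambda}\,|x-y|^p .
\]
\end{lem}
{\bf Proof: } Replacing $Z$ by $Z-Y$ and $g$ by $g(t,x+Y_t)$, we may suppose $Y=0$. Dividing both time and space by $\lambda$ turns the noise into a standard Brownian motion and leaves the bound on $g$ unchanged. So for $t-s\le\lambda$, (\ref{mnp}) gives the inequality with constant $\Lambda_p$ for smooth compactly supported drifts. It extends to $g$ by mollification, truncation and the lemmas of Gronwall and Fatou. In general we cut $[s,t]$ into at most $1+(t-s)/\lambda$ intervals of length at most $\lambda$ and use the independence of the increments of $W$. \qed

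\section{Averaging along Gaussian trajectories}

In this section and the next, $X$ is a Gaussian noise such that, for some $h\in\,]0,\frac12]$ and $\kappa\in\,]0,1[$,
\begin{equation}\label{H}
E(X^1_t-X^1_s)^2\le C|t-s|^{2h},\qquad \lambda(\eps)\ge c\,\eps^{\kappa}.
\end{equation}
Every fBm satisfies these conditions. We fix $a\in\,]0,\frac12[$ with
\begin{equation}\label{a}
(1+\kappa)(1+5a)\le2-4a .
\end{equation}
Let $\rho$ be a smooth probability density supported in the unit ball of $\R^d$. For a real or vector valued Borel function $b$ with $|b|\le1$, let $b_k$ be the convolution of $b$ in $x$ with $2^{kd}\rho(2^k\cdot)$. It is $C2^k$-Lipschitz in $x$. We denote by $\Theta_M$ the set of $1$-Lipschitz functions $\theta:[0,1]\to\R^d$ bounded by $M$.

\begin{prop}\label{pav}
Almost surely, for every $M$ there is $j_0$ such that for $j\ge j_0$, $\theta\in\Theta_M$ and $0\le s\le t\le1$,
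\begin{equation}\label{av}
\Big|\int_s^t(b-b_j)(r,X_r+\theta_r)\,dr\Big|\le C\,2^{-aj}\,(t-s+2^{-j}).
\end{equation}
The constant $C$ is not random.
\end{prop}
{\bf Proof: } i) Put $g_k=b_{k+1}-b_k$, $m=\lceil(1+a)k\rceil$, $n=\lceil(1+5a)k\rceil$, $\ell=2^{-n}$ and $L=2^{n-m}\ge2^{4ak-1}$. Let $\sigma^2=\lambda(\ell)\ell$. By (\ref{H}) and (\ref{a}), $2^{-k}/\sigma\le C2^{-2ak}$. If $\xi$ is a centered Gaussian vector with covariance $v\,\mathrm{Id}$ and $v\ge\sigma^2$, then $y\mapsto E\,b(t,y+\xi)$ is $C/\sigma$-Lipschitz. Therefore
\begin{equation}\label{cm}
|E\,g_k(t,y+\xi)|\le C2^{-k}/\sigma\le C2^{-2ak}.
\end{equation}
Let $I$ be a dyadic interval of length $2^{-m}$. For $u\in[0,\ell[$ put $t_i=\inf I+u+i\ell$. Then
\[
A(I,x):=\frac1{|I|}\int_Ig_k(r,X_r+x)\,dr=\frac1\ell\int_0^\ell\frac1L\sum_{i=0}^{L-1}g_k(t_i,X_{t_i}+x)\,du .
\]
For fixed $u$, the points $0,t_1,\dots,t_{L-2},1$ form an $\ell$-separated subdivision. We apply Lemma \ref{lsum} and condition on $Y$. By (\ref{cm}), each term with $1\le i\le L-2$ is a bounded martingale difference plus a remainder of size at most $C2^{-2ak}$. Burkholder's inequality gives, for every $p\ge2$,
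\[
\|A(I,x)\|_{L^p(\Omega)}\le 4L^{-1}+C2^{-2ak}+C_pL^{-1/2}\le C_p2^{-2ak}.
\]
Let $G_k(b)$ be the maximum of $|A(I,x)|$ over all such $I$ and all $x\in2^{-m}\Z^d$ with $|x|\le2^k$. There are at most $C2^{Ck}$ pairs $(I,x)$. Taking $p$ large we obtain
\begin{equation}\label{G}
E\,G_k(b)\le C2^{-3ak/2},
\end{equation}
with $C$ independent of $b$.

ii) Let $\theta\in\Theta_M$ and $2^k\ge M+\sqrt d$. On each $I$, the function $\theta$ stays within $C2^{-m}$ of one of the points $x$ above. Replacing $\theta$ by $x$ changes $g_k$ by at most $C2^{k-m}\le C2^{-ak}$. The interval $[s,t]$ is a union of intervals $I$ and of at most two shorter pieces, so
\begin{equation}\label{gk}
\Big|\int_s^tg_k(r,X_r+\theta_r)\,dr\Big|\le\big(G_k(b)+C2^{-ak}\big)(t-s+2^{-k}).
\end{equation}
By (\ref{G}) and the Borel--Cantelli lemma, almost surely $G_k(b)\le2^{-ak}$ for large $k$. Summing (\ref{gk}) gives (\ref{av}) with $b_k$ in place of $b$, for all $k\ge j\ge j_0$.

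iii) The Borel set $N$ where $b_k$ does not converge to $b$ is Lebesgue negligible. By dominated convergence, it remains to show that almost surely $\int_0^11_N(r,X_r+\theta_r)dr=0$ for all $\theta\in\Theta_M$. Fix a large $j$ and an open set $U\supset N$ of measure at most $2^{-(d+1)j}$. Let $v=1_U$. Since $U$ is open, $v\le\liminf_kv_k$. Moreover the integral of $v_j$ along any path is at most $C2^{jd}|U|\le C2^{-j}$. By Fatou's lemma and (\ref{gk}),
\[
\sup_{\theta\in\Theta_M}\int_0^11_N(r,X_r+\theta_r)\,dr\le C2^{-j}+2\sum_{k\ge j}\big(G_k(v)+C2^{-ak}\big).
\]
By (\ref{G}) the right side has expectation at most $C2^{-aj}$. Its lower limit as $j\to\infty$ is thus zero almost surely. \qed

\section{Existence and uniqueness in the Gaussian case}

\begin{thm}\label{tpos}
Let $X$ be a Gaussian noise satisfying (\ref{H}) and
\begin{equation}\label{div}
\int_0^1\lambda(\eps)\,\frac{d\eps}{\eps}=\infty .
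\end{equation}
Then $X$ is regularizing. For each bounded Borel drift, the solutions are adapted to the completed filtration of $X$, and almost surely they form a flow of homeomorphisms of $\R^d$, jointly continuous in $(s,t,x)$.
\end{thm}

Dividing $Z$, $X$ and $b$ by a constant, we may suppose $|b|\le1$. Every solution is then of the form $X+\theta$ with $\theta$ $1$-Lipschitz. We extend $\theta$ by constants outside its interval of definition. We fix $\beta=a/6$, a number $p>(d+4)/\beta$ and an integer $\gamma>4/h$, and we set
\[
\lambda_j=\lambda(2^{-\gamma j}),\qquad T_j=\frac{j\,\lambda_j}{\log_2\Lambda_p}.
\]

Let $\pi_j$ denote linear interpolation on the grid $2^{-\gamma j}\Z$. On a product space, take a Brownian motion $W'$ independent of $X$ and define
\[
X^{(j)}=\pi_jX+\sqrt{\lambda_j}\,(W'-\pi_jW').
\]
By Fubini's theorem, a property of $X$ which holds almost surely on the product space holds almost surely on the original one. The paths of $X$ and $W'$ are H\"older of order $h/2$. Hence, almost surely, for large $j$,
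\begin{equation}\label{close}
\|X-X^{(j)}\|_\infty\le2^{-2j}.
\end{equation}
The Brownian bridges $W-\pi_jW$ are independent of $\pi_jW$. So Lemma \ref{lsum} shows that $X^{(j)}$ has the law of $\sqrt{\lambda_j}\,W+Y$, with $Y$ piecewise linear and independent of $W$. Let $\phi^j$ be the flow of the equation with drift $b_j$ and noise $X^{(j)}$.

\begin{lem}\label{lhol}
Almost surely, for all large $j$,
\[
|\phi^j_{s,t}(x)-\phi^j_{s,t}(y)|\le2^{\beta j}|x-y|^{1-\beta}
\]
whenever $s,t\in2^{-j}\Z\cap[0,1]$, $0\le t-s\le T_j$, $|x|\le j$ and $|x-y|\le1$.
\end{lem}
{\bf Proof: } Conditioning on $Y$ and applying Lemma \ref{lflow}, we get
\[
E|\phi^j_{s,t}(x)-\phi^j_{s,t}(y)|^p\le\Lambda_p2^j|x-y|^p .
\]
Since $\beta>d/p$, Kolmogorov's criterion shows that the H\"older seminorm of order $1-\beta$ of $\phi^j_{s,t}$ on any ball of radius $2$ has $p$-th moment at most $C2^j$. We need $Cj^d$ balls and at most $C4^j$ pairs $(s,t)$. The assertion thus fails at rank $j$ with probability at most $Cj^d2^{(3-\beta p)j}$, which is summable. \qed

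\begin{lem}\label{lscale}
Almost surely, for every $M$ and all large $j$, the following holds. Let $Z,Z'$ be solutions with drift $b$ on an interval $[s,t]$ of length at most $T_j$, such that $Z-X$ and $Z'-X$ are bounded by $M$. Then
\[
|Z_s-Z'_s|\le2^{-j}\quad\Longrightarrow\quad|Z_t-Z'_t|\le2^{-2\beta j}.
\]
\end{lem}
{\bf Proof: } Put $\delta=2^{-j}$. The function $Z-Z'$ is $2$-Lipschitz, so the claim is clear if $t-s\le2\delta$. Otherwise let $s'$ and $t'$ be the first and last points of $\delta\Z$ in $[s,t]$. Then $|Z_{s'}-Z'_{s'}|\le3\delta$.

Let $u\in\delta\Z\cap[s',t'[$ and $e_r=Z_r-\phi^j_{u,r}(Z_u)$. By (\ref{av}) and (\ref{close}), for $r\in[u,u+\delta]$,
\[
|e_r|\le C2^{-aj}\delta+2\delta^2+C2^j\int_u^r|e_v|\,dv .
\]
As $2^j\delta=1$, Gronwall's lemma gives $|e_{u+\delta}|\le C\delta^{1+a}$. By the flow property,
\[
Z_{t'}-\phi^j_{s',t'}(Z_{s'})=\sum_u\Big[\phi^j_{u+\delta,t'}(Z_{u+\delta})-\phi^j_{u+\delta,t'}(Z_{u+\delta}-e_{u+\delta})\Big].
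\]
There are at most $1/\delta$ terms, and Lemma \ref{lhol} applies to each of them once $j\ge M+\|X\|_\infty$. The sum is therefore bounded by
\[
C\delta^{-1-\beta+(1+a)(1-\beta)}\le C\delta^{a-3\beta}=C\delta^{3\beta}.
\]
The same is true for $Z'$. Using Lemma \ref{lhol} once more,
\[
|Z_t-Z'_t|\le2\delta+C\delta^{3\beta}+\delta^{-\beta}(3\delta)^{1-\beta}\le\delta^{2\beta}
\]
for large $j$. \qed

\noindent{\bf Proof} of Theorem \ref{tpos}: We begin with uniqueness. Take an integer $B\ge1/(2\beta)$ and $j_i=B^i$. Since $\lambda$ is nondecreasing,
\[
\int_{2^{-\gamma j_{i+1}}}^{2^{-\gamma j_i}}\lambda(\eps)\frac{d\eps}\eps\le\gamma j_{i+1}\lambda_{j_i}=C\,T_{j_i}.
\]
So $\sum_iT_{j_i}=\infty$ by (\ref{div}). Let $Z,Z'$ be two solutions with $Z_s=Z'_s$, and let $t\in[s,1]$. Given a large $i_0$, choose $i_1$ with $\sum_{i_0<i\le i_1}T_{j_i}\ge1$. Cut $[s,t]$ into consecutive intervals, possibly reduced to a point, of lengths at most $T_{j_{i_1}},T_{j_{i_1-1}},\dots,T_{j_{i_0+1}}$. On the interval of index $i$, Lemma \ref{lscale} transforms the bound $2^{-j_i}$ on $|Z-Z'|$ into the bound $2^{-2\beta j_i}\le2^{-j_{i-1}}$. Hence $|Z_t-Z'_t|\le2^{-j_{i_0}}$. Since $i_0$ is arbitrarily large, $Z_t=Z'_t$.

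For existence, let $Z^j$ solve (\ref{E}) with drift $b_j$ and noise $X$. The functions $Z^j-X$ lie in some $\Theta_M$, which is compact for the uniform norm. By (\ref{av}), the continuous maps $\theta\mapsto\int_0^\cdot b_j(r,X_r+\theta_r)dr$ converge uniformly on $\Theta_M$ to the corresponding map for $b$. The latter is thus continuous, and every limit point of $(Z^j)$ solves (\ref{E}). By uniqueness the whole sequence converges, so the solution is adapted.

The same compactness argument gives continuity in $(s,t,x)$. Finally, the reversed noise $X_{1-t}-X_1$ satisfies the same hypotheses as $X$. The backward equation is therefore well posed too, and its flow provides the continuous inverses. \qed

\section{Non-uniqueness for general processes}

In this section $X$ need not be Gaussian. For an interval $J\subset[0,1]$ we consider an averaged form of the regularized quadratic variation,
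\[
V_r(J)=\frac1{r^2}\iint_{\{s,t\in J,\ |t-s|\le r\}}|X_t-X_s|^2\,ds\,dt .
\]

\begin{thm}\label{tneg}
Let $q_n\ge2^{-n/2}$, $n\ge1$, be numbers such that
\begin{equation}\label{conv}
\sum_{n\ge1}\ \min_{k\le n}q_k<\infty .
\end{equation}
Suppose that almost surely, for all large $n$,
\begin{equation}\label{V}
V_{2^{-n}}(J)\le q_n|J|\quad\mbox{for every interval $J$ with }|J|\ge q_n .
\end{equation}
Then there is a bounded continuous drift $b$, smooth for $t>0$, with the following properties.
\begin{description}
\item{i)} Almost surely, (\ref{E}) has two solutions starting from a same point at time $0$. In particular $X$ is not regularizing.
\item{ii)} If $d\ge2$, this point is the origin and $b$ is divergence free. On some probability space carrying a copy of $X$, there are two solutions from $(0,0)$ with $Z_1\ne Z'_1$ a.s., such that for every $t$ the pair $(Z,Z')|_{[0,t]}$ is conditionally independent of $X$ given $X|_{[0,t]}$. Thus pathwise uniqueness fails.
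\end{description}
\end{thm}

\subsection{One step of a random drift}

Fix a smooth function $\chi$ with compact support in $]0,1[$, $0\le\chi\le2$ and $\int\chi=1$. Let $\psi$ be uniform on $[0,2\pi[$. If $d\ge2$, let $e$ be an independent uniform unit vector in the plane of the first two coordinates, and $e^\perp$ its rotation by a right angle. Given $A,\eps>0$ and $I=[t_0,t_0+r]$, we define on $I$
\begin{equation}\label{step}
b(t,x)=A\,\chi\Big(\frac{t-t_0}r\Big)\times
\begin{cases}
\sin(x/\eps+\psi)&\mbox{if }d=1,\\
\sin(e\cdot x/\eps+\psi)\,e^\perp&\mbox{if }d\ge2.
\end{cases}
\end{equation}
We write $\EE$ for the expectation over the drift, the path of $X$ being fixed. Put
\[
\eta=\frac{Ar}\eps,\qquad w=\frac{V_r(I)}{\eps^2},\qquad\Gamma=\exp\Big(\eta^2\Big(w-\frac1{40}\Big)\Big).
\]

\begin{lem}\label{lstep}
There is a universal $\eta_0>0$ such that the following holds for $\eta\le\eta_0$.
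\begin{description}
\item{a)} Let $d\ge2$. Take two solutions with given values at time $t_0$, whose difference $D\ne0$ lies in the plane. Their difference $D'$ at time $t_0+r$ lies in the plane, $|D'|\ge|D|/2$, and
\[
\EE|D'|^{-1}\le\Gamma|D|^{-1}+\eta^2/\eps .
\]
\item{b)} Let $d=1$. Take two solutions with given values at time $t_0+r$, whose difference satisfies $0<|D|\le\eps$. Their difference $D'$ at time $t_0$ satisfies
\[
\EE|D'|^{1/2}\le\Gamma|D|^{1/2}.
\]
\end{description}
\end{lem}
{\bf Proof: } a) The drift is orthogonal to $e$, so $e\cdot(Z-X)$ is constant along solutions. Put $y=e\cdot D/(2\eps)$ and $S=\sin y/y$, with $S=1$ if $y=0$. Then
\[
\Delta:=D'-D=\eta\,(e\cdot D)\,S\,\zeta\,e^\perp,\qquad
\zeta=\int_0^1\chi(u)\cos\big(z+e\cdot X_{t_0+ru}/\eps+\psi\big)\,du,
\]
where $z$ does not depend on $\psi$. In particular $|\Delta|\le\eta|D|$. Averaging over $\psi$ and using $\cos v\ge1-v^2/2$, we find
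\begin{equation}\label{zeta}
\EE_\psi\zeta=0,\qquad\tfrac12-w\le\EE_\psi\zeta^2\le\tfrac12 .
\end{equation}
Let $\vartheta$ be the angle between $e$ and $D$. The linear term in the Taylor expansion of $|D+\Delta|^{-1}$ has mean zero, so
\[
\EE|D'|^{-1}\le\frac1{|D|}\Big(1+\frac{\eta^2}2\,\EE\big[(3\sin^2\vartheta-1)\cos^2\vartheta\;S^2\zeta^2\big]+C\eta^3\Big).
\]
The function $(3\sin^2\vartheta-1)\cos^2\vartheta$ has mean $-\frac18$ and is bounded by $1$ in absolute value. By (\ref{zeta}) and $1-S^2\le|y|$, we have $|S^2\EE_\psi\zeta^2-\frac12|\le w+|D|/\eps$. Hence
\[
\EE|D'|^{-1}\le\frac1{|D|}\Big(1-\frac{\eta^2}{32}+\frac{\eta^2w}2+C\eta^3\Big)+\frac{\eta^2}{2\eps},
\]
which proves a) for small $\eta$.

b) Translating the prescribed value of a solution amounts to translating $\psi$. So both solutions have the same mean displacement, and $\Delta=D'-D$ satisfies $\EE\Delta=0$. The difference $D_t$ and the midpoint $P_t$ of the two solutions obey
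\[
\dot D_t=2A\,\chi\Big(\frac{t-t_0}r\Big)\sin\Big(\frac{D_t}{2\eps}\Big)\cos\Big(\frac{P_t}\eps+\psi\Big).
\]
On $I$, the function $P-X$ varies by at most $\eta\eps$, and $|D_t-D|\le C\eta|D|$. Freezing these two quantities gives $\Delta=-\eta DS\zeta+O(\eta^2|D|)$, with $S$ and $\zeta$ as above and $e=1$. Here $0.9\le S^2\le1$ because $|D|\le\eps$. By (\ref{zeta}),
\[
\EE(\Delta/D)^2\ge\eta^2(0.45-w)-C\eta^3 .
\]
We conclude with $\sqrt{1+v}\le1+v/2-v^2/8+C|v|^3$, applied to $v=\Delta/D$. \qed

\subsection{Construction of the drift}

{\bf Proof} of Theorem \ref{tneg}: Choose $k(n)\le n$ such that $\bar q_n:=q_{k(n)}=\min_{k\le n}q_k$. Since $\bar q_n\to0$, we have $k(n)\to\infty$. By (\ref{conv}) there are $A_n\in\,]0,1]$ with $A_n\to0$ and $\sum\bar q_n/A_n^2<\infty$. Set
\[
r_n=2^{-k(n)},\qquad\eps_n^2=80\,\bar q_nr_n,\qquad\eta_n=\frac{A_nr_n}{\eps_n},\qquad M_n=\lceil120/\eta_n^2\rceil .
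\]
From $\bar q_n\ge r_n^{1/2}$ we get $\eta_n\to0$ and $\eps_n\ge2^{-n}$. Also $\eps_n\to0$, and
\[
\bar q_n\le M_nr_n\le C\bar q_n/A_n^2 .
\]
Thus $t_n=\sum_{i\ge n}M_ir_i$ decreases to zero. Choose $n_0$ with $t_{n_0}\le1$ and $\eta_n\le\min(\eta_0,\frac12)$ for $n\ge n_0$.

For $n\ge n_0$, cut $J_n=[t_{n+1},t_n]$ into $M_n$ steps of length $r_n$. On each step use (\ref{step}) with parameters $A_n,\eps_n$ and independent choices of $(\psi,e)$. Put $b=0$ for $t=0$ and for $t\ge t_{n_0}$. This random drift is bounded by $2$ and smooth for $t>0$. It is continuous because $A_n\to0$, and divergence free if $d\ge2$.

Fix a path satisfying (\ref{V}) for all large $n$. There is $n_1\ge n_0$ such that for $n\ge n_1$ the numbers $w$ attached to the steps of $J_n$ have sum at most
\[
V_{r_n}(J_n)/\eps_n^2\le M_n/80 .
\]
Since $120\le M_n\eta_n^2\le121$, the factors $\Gamma$ of these steps satisfy
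\begin{equation}\label{prod}
\prod_{\mbox{\scriptsize all steps of }J_n}\Gamma\le\exp(-3/2)\le\frac14,\qquad
\prod_{\mbox{\scriptsize any set of steps of }J_n}\Gamma\le\exp(2).
\end{equation}

\smallskip
{\em The case $d=1$.} Consider the solutions equal to $0$ and to $\delta>0$ at time $t_{n_1}$, and follow their difference $D$ backwards, step by step. We stop if, at the beginning of a step of $J_n$, we have $|D|>\eps_n$. Let $\Pi$ be the product of the factors $\Gamma$ of the steps already made. By Lemma \ref{lstep} b), the stopped sequence $|D|^{1/2}/\Pi$ is a nonnegative supermartingale starting from $\delta^{1/2}$. If we stop in $J_n$, then by (\ref{prod}) its value is at least
\[
2^{-n/2}\,4^{n-n_1}\exp(-2)\ge2^{-n_1/2}\exp(-2).
\]
So we ever stop with probability at most $C(2^{n_1}\delta)^{1/2}$. If we never stop, then $|D_{t_n}|\le\eps_n\to0$. The two solutions then extend to $[0,1]$ and have the same value at time $0$. Letting $\delta\to0$ along a sequence, we see that almost every drift has two solutions starting from a same point at time $0$. By Fubini's theorem, one drift has this property for almost every path of $X$.

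\smallskip
{\em The case $d\ge2$.} For $N\ge n_0$, let $\theta^N$ and $\theta'^N$ be equal to $0$ and to $(2^{-N},0,\dots,0)$ on $[0,t_N]$. Continue them so that $X+\theta^N$ and $X+\theta'^N$ solve the equation on $[t_N,1]$. Put $D^N=\theta'^N-\theta^N$ and $u_n=\EE|D^N_{t_n}|^{-1}$. Lemma \ref{lstep} a) and (\ref{prod}) give, for $n_1\le n<N$,
\[
u_n\le\tfrac14u_{n+1}+C/\eps_n\le\tfrac14u_{n+1}+C2^n,\qquad u_N=2^N .
\]
Hence $u_{n_1}\le C2^{n_1}$, uniformly in $N\ge n_1$. Each of the finitely many later steps divides $|D^N|$ by at most $2$. Consequently
\[
U(X):=\sup_N\EE|D^N_1|^{-1}<\infty\quad\mbox{a.s.}
\]
By Fubini's theorem and Fatou's lemma, we can fix one realization of $b$ and a subsequence along which
\[
E\big[\,|D_1^N|^{-1}/(1+U(X))\,\big]
\]
is bounded. Along this subsequence the random variables $|D^N_1|^{-1}$ are tight. The functions $\theta^N,\theta'^N$ are uniformly bounded and Lipschitz, so a further subsequence of $(X,\theta^N,\theta'^N)$ converges in law to some $(X,\theta,\theta')$. We have $\theta_1\ne\theta'_1$ a.s. Since $b$ is bounded and continuous, $Z=X+\theta$ and $Z'=X+\theta'$ solve (\ref{E}) from $(0,0)$. This proves i).

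Finally, let $F$ be a bounded continuous function of the three paths up to time $t$, and $\Phi$ a bounded Borel function of $X$. The processes $\theta^N,\theta'^N$ are adapted, so for each $N$
\[
E[F\,\Phi]=E\big[F\,E(\Phi\mid X_r,\,r\le t)\big].
\]
The law of $X$ does not depend on $N$, and bounded Borel functions of $X$ can be approximated in $L^1$ by bounded continuous ones. The identity therefore passes to the limit, which proves ii). \qed

\subsection{The Gaussian case}

\begin{prop}\label{pgauss}
Let $X$ be a Gaussian noise. Suppose that
\begin{description}
\item{a)} $E(X^1_t-X^1_s)^2\le q_n2^{-n}$ for $|t-s|\le2^{-n}$, where the positive numbers $q_n$ satisfy (\ref{conv}) and $\liminf q_n^{1/n}\ge1$;
\item{b)} there are $C,\delta>0$ such that $\int_0^{1-u}|g(t+u)-g(t)|^2dt\le Cu^{1+\delta}$ for all $u\in[0,1]$ and all $g$ in the Cameron--Martin unit ball of $X^1$.
\end{description}
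Then the conclusions of Theorem \ref{tneg} hold.
\end{prop}
{\bf Proof: } Let $r=2^{-n}$. The quantity $V_r(J)^{1/2}$ is a continuous seminorm of the path. By a), $EV_r(J)\le2dq_n|J|$. By b), the square of this seminorm is at most $Cr^\delta$ on the Cameron--Martin unit ball of $X$. The Gaussian concentration inequality gives
\[
P\big(V_r(J)>8dq_n|J|\big)\le\exp(-c\,q_n|J|\,2^{\delta n}).
\]
We apply this to the intervals with endpoints in $L_n^{-1}\Z$, where $L_n=\lceil1/q_n\rceil$. Since $L_n$ grows subexponentially, the Borel--Cantelli lemma shows that for large $n$ all of them satisfy $V_r(J)\le8dq_n|J|$. Any interval of length at least $q_n$ is contained in one of them which is at most three times longer. So Theorem \ref{tneg} applies to a large multiple of $(q_n)$. \qed

\begin{cor}\label{cdini}
Let $X$ be a Gaussian noise with a covariance measure. Suppose $E(X^1_t-X^1_s)^2\le|t-s|\,q(|t-s|)$, where $q$ is nondecreasing, bounded, and $\int_0^1q(r)dr/r<\infty$. Then the conclusions of Theorem \ref{tneg} hold.
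\end{cor}
{\bf Proof: } Condition a) holds with $q_n=q(2^{-n})+n^{-2}$. Let $g$ be in the Cameron--Martin unit ball. Testing against step functions with values $\pm1$ shows that its total variation is at most $|\mu|([0,1]^2)^{1/2}$. Hence $\int|g(t+u)-g(t)|dt\le Cu$. Also $|g(t+u)-g(t)|\le Cu^{1/2}$, so b) holds with $\delta=\frac12$. \qed

\section{The integral test and some examples}

In this section $X$ is a Gaussian noise and $Q(t)=E(X^1_t)^2$. We write $\hat\varphi(\xi)=\int e^{-it\xi}\varphi(t)dt$. For the properties of regularly varying functions we refer to Chapter 1 of \cite{BGT}.

\begin{lem}\label{lfour}
Let $g\ge0$ be even, and suppose that $\|\varphi\|_\HH^2\ge\int|\hat\varphi|^2g\,d\xi$ for all step functions on $[0,1]$. For each $\xi_0>0$ there are $c>0$ and $L>\xi_0$ such that
\[
\lambda(\eps)\ge c\inf_{\xi_0\le\xi\le L/\eps}g(\xi).
\]
\end{lem}
{\bf Proof: } The map $\varphi\mapsto\hat\varphi1_{[-\xi_0,\xi_0]}$ is compact on $L^2([0,1])$, and a nonzero $\hat\varphi$ is entire, hence not supported in $[-\xi_0,\xi_0]$. It follows that $\int_{|\xi|>\xi_0}|\hat\varphi|^2\ge2c\|\varphi\|_{L^2}^2$ for some $c>0$.

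Let $\varphi$ be a step function on an $\eps$-separated subdivision, extended by zero. For $0\le u\le\eps$,
\[
\|\varphi(\cdot+u)-\varphi\|_{L^2}^2\le4(u/\eps)\|\varphi\|^2_{L^2}.
\]
We apply Plancherel's identity and average over $u\in[0,2\eps/L]$, with $L\ge2$. For $|\xi|\ge L/\eps$ the average of $|e^{iu\xi}-1|^2$ is at least $1$. So $\int_{|\xi|\ge L/\eps}|\hat\varphi|^2\le(8\pi/L)\|\varphi\|_{L^2}^2$. It suffices to take $L$ so large that $8\pi/L\le c$. \qed

\subsection{$X$ has a regularly varying spectral density}

Suppose that $X$ has stationary increments with spectral density $f$. This means that
\[
\|\varphi\|_\HH^2=\int_\R|\hat\varphi(\xi)|^2f(\xi)\,d\xi ,
\]
where $f\ge0$ is even and $\int f(\xi)(1+\xi^2)^{-1}d\xi<\infty$. For the fBm, $f(\xi)=c|\xi|^{1-2H}$.

\begin{thm}\label{tspec}
Let $f$ be regularly varying at infinity with index $\alpha<1$, and let $d\ge1$. Then $X$ is regularizing if and only if
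\[
\int_0^1\Big(\inf_{r\le t\le1}\frac{Q(t)}t\Big)\frac{dr}r=\infty .
\]
If the integral diverges, the conclusions of Theorem \ref{tpos} hold. If it converges, those of Theorem \ref{tneg} hold.
\end{thm}
{\bf Proof: } Put $\bar q(r)=\inf_{r\le t\le1}Q(t)/t$. We have $Q(t)=4\int\sin^2(t\xi/2)\,\xi^{-2}f(\xi)d\xi$, which is positive for $t>0$. If $\alpha<0$, then $Q(t)\le Ct^{1+\delta}$ for some $\delta>0$, and the integral converges. If $0\le\alpha<1$, Karamata's theorem gives
\begin{equation}\label{Qf}
Q(t)\asymp t\,f(1/t),\qquad t\to0 .
\end{equation}
In particular the integral diverges when $\alpha>0$.

Suppose that it diverges, so that $\alpha\ge0$. By Lemma \ref{lfour} with $\xi_0$ large and by (\ref{Qf}), $\lambda(\eps)\ge c\,\bar q(\eps/L)$. This gives (\ref{div}). By (\ref{Qf}) and Potter's bounds, $\bar q(r)\ge cr^{1/2}$ and $Q(t)\le Ct^{2h}$ for some $h>0$. So (\ref{H}) holds and Theorem \ref{tpos} applies.

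Suppose that it converges, so that $\alpha\le0$. We check the hypotheses of Proposition \ref{pgauss}. If $\alpha<0$, take $q_n=Cn^{-2}$. If $\alpha=0$, take $q_n=2^n\sup_{t\le2^{-n}}Q(t)$. Since $Q(t)/t$ is then comparable to a slowly varying function, $q_n^{1/n}\to1$ and $\min_{k\le n}q_k\le C\bar q(2^{-n})$. This proves a).

For b), every $g$ in the Cameron--Martin unit ball has the form
\[
g(t)=\int\frac{e^{it\xi}-1}{i\xi}\,v(\xi)f(\xi)\,d\xi,\qquad\int|v|^2f\le1 .
\]
Choose $\xi_0$ with $f(\xi)\le|\xi|^{1/2}$ for $|\xi|\ge\xi_0$. The part of $g$ coming from $|\xi|\le\xi_0$ is uniformly Lipschitz. By Plancherel's identity, the contribution of the other part to the integral in b) is at most
\[
C\sup_{|\xi|\ge\xi_0}\min(u^2,\xi^{-2})f(\xi)\le Cu^{3/2}.
\]
So b) holds. \qed

\begin{cor}
If in addition $f$ is monotone near infinity, then $X$ is regularizing if and only if its paths almost surely do not belong to $H^{1/2}([0,1])$.
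\end{cor}
{\bf Proof: } By (\ref{Qf}) and monotonicity, the test is equivalent to $\int_0^1Q(t)t^{-2}dt=\infty$. This means that $\iint|X_t-X_s|^2|t-s|^{-2}dsdt$ has infinite expectation. By the Gaussian zero-one law and Fernique's theorem, the double integral is then almost surely infinite. Otherwise it is almost surely finite. \qed

\begin{ex}\label{exlog}{\rm
Let $f(\xi)=\log^{-\nu}(e+|\xi|)$ with $\nu>0$. By P\'olya's criterion, $X$ has a nonnegative covariance measure. Since $Q(t)\asymp t/\log^\nu(1/t)$, its quadratic variation is zero. It is regularizing if and only if $\nu\le1$. For $\nu=1$, Dudley's bound shows that the paths are H\"older of order $\frac12$. So the condition ``H\"older of order greater than $\frac12$'' in \cite{HR} cannot be relaxed to $\frac12$.}
\end{ex}

\begin{rem}{\rm
The infimum in the test cannot be removed. The density equal to $(\log\xi)^{-2-2\sin\log\log\xi}$ for large $\xi$ is slowly varying. It gives $\int_0^1Q(t)t^{-2}dt=\infty$, but $\bar q(r)\le C\log^{-4}(1/r)$ near zero. This noise is not regularizing, although its paths are not in $H^{1/2}$.}
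\end{rem}

\subsection{$X$ has stationary increments and a covariance measure}

As in Section 4.5 of \cite{KRT}, suppose that $X$ has stationary increments and that $m=Q''/2$ is a Radon measure, $Q$ being extended as an even function. Then
\[
\|\varphi\|_\HH^2=\int m(du)\int\varphi(s)\varphi(s+u)\,ds,\qquad[X^1]_t=m(\{0\})\,t .
\]
The logarithmic energy in (\ref{logen}) is infinite exactly when
\[
\mathcal I=\int_{[-1,1]}\log\frac1{|u|}\,|m|(du)
\]
is infinite. This is the case if $m(\{0\})>0$.

\begin{thm}\label{tmeas}
\begin{description}
\item{i)} If $\mathcal I<\infty$, then $X$ is not regularizing.
\item{ii)} If $m(\{0\})>0$, then $X$ is regularizing.
\item{iii)} Suppose that near the origin $m$ has a positive density $m(u)$, nonincreasing in $|u|$ and regularly varying at zero. Then $X$ is regularizing if and only if $\mathcal I=\infty$.
\end{description}
\end{thm}
{\bf Proof: } We have $Q(t)=\int(t-|u|)^+m(du)\le t\,q(t)$, where $q(t)=|m|([-t,t])$. This gives the first condition in (\ref{H}). Since $\int_0^1q(r)dr/r=\mathcal I$, Corollary \ref{cdini} proves i). For the positive statements it is enough, by stationarity and concatenation, to apply Theorem \ref{tpos} on a short interval $[0,\ell]$.

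For ii), choose $\ell$ with $|m|(\{0<|u|\le\ell\})\le m(\{0\})/2$. On $[0,\ell]$ we then have $\lambda(\eps)\ge m(\{0\})/2$.

For iii), let $\mathcal I=\infty$. Since $m$ is integrable, its index is $-1$. By Karamata's theorem, $F(r)=\int_0^rm(u)du$ is slowly varying and $rm(r)=o(F(r))$. Choose $\ell$ so small that $m$ is nonincreasing on $]0,\ell]$ and $rm(r)\le F(r)/100$ there. For $\varphi$ supported in $[0,\ell]$,
\[
\|\varphi\|_\HH^2=\frac1{2\pi}\int|\hat\varphi|^2g\,d\xi,\qquad g(\xi)=2\int_0^\ell m(u)\cos(\xi u)\,du .
\]
For $|\xi|\le1/\ell$, $g$ is positive. For $r=1/|\xi|<\ell$, we split the integral at $r$ and use the second mean value theorem:
\[
g(\xi)\ge2\cos(1)F(r)-4rm(r)\ge F(r).
\]
Lemma \ref{lfour}, on the interval $[0,\ell]$, gives $\lambda(\eps)\ge cF(c\eps)$. Slow variation yields (\ref{H}), and $\mathcal I=\infty$ yields (\ref{div}). \qed

\subsection{$X$ is a bifractional Brownian motion with $2HK\ge1$}

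This process \cite{HV}, the leading example of \cite{KRT}, has covariance
\[
2^{-K}\big((s^{2H}+t^{2H})^K-|t-s|^{2HK}\big),\qquad H\in\,]0,1[,\quad K\in\,]0,1].
\]
Its increments are not stationary for $K<1$. For $2HK\ge1$ it has a covariance measure, and $E(X^1_t-X^1_s)^2\le2^{1-K}|t-s|^{2HK}$.

\begin{prop}
For $2HK\ge1$, the bifractional Brownian motion is regularizing if and only if $2HK=1$.
\end{prop}
{\bf Proof: } For $2HK>1$ we apply Corollary \ref{cdini}. Let $2HK=1$ and $K<1$, the case $K=1$ being Brownian motion. Differentiating the covariance gives
\[
\|\varphi\|_\HH^2=2^{1-K}\|\varphi\|_{L^2}^2-\iint k(s,t)\varphi(s)\varphi(t)\,ds\,dt,
\]
\[
k(s,t)=\frac{1-K}{2^KK}\,(s^{1/K}+t^{1/K})^{K-2}(st)^{1/K-1}.
\]
The kernel $k$ is positive, symmetric and homogeneous of degree $-1$. By Theorem 319 of \cite{HLP}, its norm on $L^2(\R_+)$ is at most
\[
\int_0^\infty k(1,t)\,t^{-1/2}dt=2^{-K}\,\frac{\Gamma(1-K/2)^2}{\Gamma(1-K)}\le2^{-K}.
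\]
Here $\Gamma$ is Euler's function, and the last step is its log-convexity. So $\lambda(\eps)\ge2^{-K}$ and Theorem \ref{tpos} applies. \qed

\section{On the Girsanov transform}

We finally determine when the Girsanov method is available for all bounded drifts. The main tool is a factorization theorem of Maurey \cite{Ma}: if $S$ is a bounded operator from a Hilbert space into $L^1([0,1])$, there is a positive integrable function $v$ such that $\int|S\varphi|^2/v\le\|\varphi\|^2$ for all $\varphi$.

\begin{prop}\label{pgir}
For a real continuous centered Gaussian process $X$ with $X_0=0$, the following are equivalent.
\begin{description}
\item{i)} For every bounded Borel function $u$, the law of $X+\int_0^\cdot u_rdr$ is absolutely continuous with respect to the law of $X$.
\item{ii)} $X$ has the law of $\int_0^\cdot\sigma\,dW+Y$, where $\sigma>0$ is a bounded deterministic function with $\int_0^1\sigma^{-2}<\infty$, and $Y$ is a continuous process independent of $W$.
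\item{iii)} For every bounded process $u$, progressively measurable for the filtration of $X$, the law of $X+\int_0^\cdot u_rdr$ is equivalent to the law of $X$.
\end{description}
\end{prop}
{\bf Proof: } Assume i). By the Cameron--Martin theorem and the closed graph theorem, $u\mapsto\int_0^\cdot u$ is bounded from $L^\infty$ into the Cameron--Martin space. By duality, $\|\varphi\|_{L^1}\le C\|\varphi\|_\HH$ for step functions. So the identity extends to a bounded operator from $\HH$ into $L^1$. Let $v$ be given by Maurey's theorem, and put $\sigma^2=1/(1+v)$. Then $\int\varphi^2\sigma^2\le\|\varphi\|_\HH^2$. The covariance of $X$ minus that of $\int\sigma dW$ is thus the covariance of a Gaussian process $Y$. Its increments have smaller variance than those of $X$, so it has a continuous version by the comparison theorem of \cite{MS}. This proves ii).

Assume ii). We realize $X$ as $\int\sigma dW+Y$ and add $Y$ to the initial $\sigma$-field. The integral $\int(u/\sigma)^2$ is bounded. By the classical Girsanov theorem, $W+\int u/\sigma$ is a Brownian motion independent of $Y$ under an equivalent probability, which leaves the law of $Y$ unchanged. Under this probability $X+\int u$ has the original law of $X$. This gives iii), which contains i). \qed

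\begin{rem}{\rm
Under ii), $\sum_iE(X_{t_i}-X_{t_{i-1}})^2\ge\int_0^1\sigma^2>0$ for every subdivision. So a covariance measure satisfying ii) must charge the diagonal. For the noises of Example \ref{exlog} with $0<\nu\le1$, it follows that some bounded deterministic drift makes the law singular, two translates of a Gaussian measure being either equivalent or singular. By Theorem \ref{tspec}, these noises nevertheless make every equation with bounded Borel drift well posed.}
\end{rem}

\begin{thebibliography}{99}
\bibitem{BH} P. Baxendale and T. E. Harris, Isotropic stochastic flows. {\em Ann. Probab.} 14 (1986), 1155--1179.
\bibitem{Be} S. M. Berman, Local nondeterminism and local times of Gaussian processes. {\em Indiana Univ. Math. J.} 23 (1973), 69--94.
\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, {\em Regular Variation}. Cambridge University Press, 1987.
\bibitem{Bo} V. I. Bogachev, {\em Gaussian Measures}. American Mathematical Society, 1998.
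\bibitem{CG} R. Catellier and M. Gubinelli, Averaging along irregular curves and regularisation of ODEs. {\em Stochastic Process. Appl.} 126 (2016), 2323--2366.
\bibitem{Da} A. M. Davie, Uniqueness of solutions of stochastic differential equations. {\em Int. Math. Res. Not.} (2007), rnm124.
\bibitem{DMR} G. Di Nunno, Y. Mishura and K. Ralchenko, Stochastic differential equations driven by additive Volterra--L\'evy and Volterra--Gaussian noises. arXiv:2008.10854.
\bibitem{GG} L. Galeati and M. Gerencs\'er, Solution theory of fractional SDEs in complete subcritical regimes. {\em Forum Math. Sigma} 13 (2025).
\bibitem{HLP} G. H. Hardy, J. E. Littlewood and G. P\'olya, {\em Inequalities}, 2nd edition. Cambridge University Press, 1952.
\bibitem{HR} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.
\bibitem{HV} C. Houdr\'e and J. Villa, An example of infinite dimensional quasi-helix. {\em Contemp. Math.} 336 (2003), 195--201.
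\bibitem{KRT} I. Kruk, F. Russo and C. A. Tudor, Wiener integrals, Malliavin calculus and covariance measure structure. {\em J. Funct. Anal.} 249 (2007), 92--142; arXiv:math/0606069.
\bibitem{Le} K. L\^e, A stochastic sewing lemma and applications. {\em Electron. J. Probab.} 25 (2020), paper 38.
\bibitem{MS} M. B. Marcus and L. A. Shepp, Sample behavior of Gaussian processes. {\em Proc. Sixth Berkeley Symp. Math. Statist. Probab.} 2 (1972), 423--441.
\bibitem{Ma} B. Maurey, Th\'eor\`emes de factorisation pour les op\'erateurs lin\'eaires \`a valeurs dans les espaces $L^p$. {\em Ast\'erisque} 11 (1974).
\bibitem{MNP} S.-E. A. Mohammed, T. K. Nilssen and F. N. Proske, Sobolev differentiable stochastic flows for SDEs with singular coefficients: applications to the transport equation. {\em Ann. Probab.} 43 (2015), 1535--1576.
\bibitem{NO} D. Nualart and Y. Ouknine, Regularization of differential equations by fractional noise. {\em Stochastic Process. Appl.} 102 (2002), 103--116.
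\bibitem{Sh} A. V. Shaposhnikov, Some remarks on Davie's uniqueness theorem. {\em Proc. Edinb. Math. Soc.} 59 (2016), 1019--1035.
\bibitem{Ve} A. Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations. {\em Math. USSR Sb.} 39 (1981), 387--403.
\bibitem{Zv} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift. {\em Math. USSR Sb.} 22 (1974), 129--149.
\end{thebibliography}

\end{document}
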